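\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\vs}{\varsigma}

\begin{document}

\title{Superdiffusivity of a momentum conserving gas in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the self-diffusion coefficient, the shear viscosity and the heat
conductivity of a two dimensional gas with random collisions grow like
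$(\log t)^{1/2}$, up to powers of $\log\log t$. The collisions conserve momentum
and energy, and the free motion is perturbed by a Brownian noise of arbitrarily
small strength. The result holds at every density and temperature.
\end{abstract}

\section{Introduction}

We consider a gas of point particles in the plane. Each particle travels with its
own velocity, and its position is subject in addition to a small Brownian noise.
Nearby particles collide at random times, and a collision gives their relative
velocity a new, uniformly chosen direction. Mass, momentum and energy are
conserved. This is a continuum version of the lattice gases from which the
Navier--Stokes equations were derived in dimension three \cite{EMY,QY}.

Start the gas in equilibrium and let $X(t)$ be the displacement of a tagged
particle. We ask how the self-diffusion coefficient
$$
\frac1{4t}\,E|X(t)|^2,
$$
and the corresponding coefficients for momentum and energy, behave as $t\to\infty$.

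Alder and Wainwright \cite{AW} found in simulations of hard discs that the velocity
autocorrelation decays like $1/t$. The tail is due to slowly decaying vortices
\cite{AW,DC,EHL}, and it suggests that a two dimensional fluid has no finite
transport coefficients. Since a diverging viscosity shortens the life of the
vortices, the rate has to be determined self-consistently. Wainwright, Alder and
Gass \cite{WAG} and Forster, Nelson and Stephen \cite{FNS} predicted
$(\log t)^{1/2}$.

The rigorous study of such divergences goes back to Landim, Quastel, Salmhofer and
Yau \cite{LQSY}. They wrote the diffusion coefficient of the asymmetric exclusion
process as a resolvent, expanded the resolvent equation by degree, and obtained
lower bounds from a truncation of the resulting continued fraction. Yau \cite{Y}
went to large degree and found the exponent $2/3$ in dimension two. Gaussian
scaling limits are now known for several systems of that class \cite{CMT,CKM,M},
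all with one conserved quantity. The exponent $1/2$ has been established for the
anisotropic KPZ equation \cite{CET}, and for a Brownian particle in a prescribed,
frozen Gaussian flow \cite{CHT,CMOW,ABK}, following the bounds of \cite{TV}.

Less is known when momentum is conserved. The harmonic crystal with conservative
noise is explicitly solvable, and its conductivity grows like $\log t$ \cite{BBO}.
The incompressible stochastic Navier--Stokes equation has been studied at weak
coupling \cite{CK}. The closest work to ours is that of Landim, Ram\'\i rez and
Yau \cite{LRY}. They proved that the viscosity of a two dimensional lattice gas
grows at least like $\log\log t$, in the sense of Laplace transforms, and argued
that the true rate is $(\log t)^{1/2}$. To our knowledge this rate has not been
proved for any particle system that conserves momentum, and for a tagged particle
in such a system the divergence itself was open.

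In this article we prove the $(\log t)^{1/2}$ law for the gas described above, for
all three coefficients and at every large time. We use the resolvent hierarchy of
\cite{LQSY}, but we do not truncate it by degree. We keep only those states in
which each new pair of modes lives on a much shorter scale than its predecessors
and is not out of resonance with them because of sound waves. These states form a
tree, on which the continued fraction closes. All the other states together cost a
factor $\log\log t$. The ordering of scales is in the spirit of
\cite{FNS,CMOW,ABK}, and the comparison with a solvable resolvent is in the spirit
of \cite{QV}. The Brownian noise is needed in the proof. We do not treat the gas
without it, nor deterministic hard discs, nor the lattice gas of \cite{LRY}.

\subsection{The gas and the main results}

We work on the torus $(\R/N\Z)^2$ and take $N$ large before $t$. A particle is a
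point $z=(x,\xi)$, where $x$ is its position and $\xi=(v,c)$ consists of a
velocity $v\in\R^2$ and a colour $c=\pm1$. Colours play no role in the dynamics.
Let $\mu$ be the product of the standard Gaussian law of $v$ and the uniform law
of $c$. For a function of $(\xi,\xi')$, let $Q$ denote the average over rotations
of $v-v'$, with $v+v'$, $c$ and $c'$ fixed. It is an orthogonal projection in
$L^2(\mu\otimes\mu)$.

Fix $\e>0$ and a bounded, radial, compactly supported function $W\ge0$ with
$\int W>0$. The generator is $\cL=\A+\cS$, where
\begin{equation}
\A=\sum_i v_i\cdot\nabla_{x_i},\qquad
\cS=\e\sum_i\Delta_{x_i}+\sum_{i<j}W(x_i-x_j)(Q_{ij}-1).
\end{equation}
The Poisson process of intensity $dz=dx\,\mu(d\xi)$ is invariant. In its $L^2$
space $\A$ is antisymmetric and $\cS$ is symmetric. We write $E$ for expectation
in the stationary process. Other densities and temperatures reduce to this one by
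a change of units, which alters only $\e$ and $W$.

The currents of colour, transverse momentum and heat are, up to normalization,
\begin{equation}\label{currents}
j_\sC=cv_1,\qquad j_\sT=v_1v_2,\qquad j_\sH=v_1(4-|v|^2)/\sqrt8 .
\end{equation}
For $j$ one of these, put
$$
J=\frac1N\sum_i j(\xi_i),\qquad V(t)=E\Big(\int_0^tJ(s)\,ds\Big)^2 .
$$
Then $V(t)/2t$ is the Green--Kubo expression for the self-diffusion coefficient,
the shear viscosity or the heat conductivity. Let
$R(t)=N^{-2}E\sum_i|X_i(t)|^2$ be the mean square displacement per particle, where
$X_i(t)\in\R^2$ is the displacement of particle $i$.

\begin{theorem}\label{main}
For each of the currents \eqref{currents} there is $C<\infty$ such that, for all
large $t$ and all $N\ge N_0(t)$,
\begin{equation}
\frac{(\log t)^{1/2}}{C(\log\log t)^3}\;\le\;\frac{V(t)}t\;\le\;
C(\log t)^{1/2}\log\log t .
\end{equation}
The same bounds hold for $R(t)/t$.
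\end{theorem}

The last assertion follows from the case $j=j_\sC$. Indeed, averaging over the
colours gives $V(t)=N^{-2}E\sum_i(\int_0^tv_{i,1}\,ds)^2$, and $X_i(t)$ differs
from $\int_0^tv_i\,ds$ by a Brownian motion. Hence
$R(t)^{1/2}=(2V(t))^{1/2}+O(t^{1/2})$.

For $\lambda>0$ let
$$
F=(\lambda-\cL)^{-1}J,\qquad
D(\lambda)=\la J,F\ra=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}V(t)\,dt .
$$
The theorem is a consequence of the following resolvent estimate.

\begin{lemma}\label{res}
There is $C<\infty$ such that, for all small $\lambda$ and all $N\ge N_0(\lambda)$,
$$
\frac{|\log\lambda|^{1/2}}{C\log|\log\lambda|}\le D(\lambda)\le
C|\log\lambda|^{1/2}\log|\log\lambda| .
$$
\end{lemma}

To deduce Theorem \ref{main}, take $\lambda=1/t$ and write
$\int_0^sJ=\lambda\int_0^sF+F(0)-F(s)+M_s$, where $M_s$ is a martingale of
variance $2s\la F,-\cS F\ra$. Since $D=\lambda\|F\|^2+\la F,-\cS F\ra$,
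\begin{equation}\label{KV}
\sup_{s\le t}V(s)\le CtD(1/t).
\end{equation}
This gives the upper bound. By stationarity $V^{1/2}$ is subadditive, so
$V(s)\le2(s/t)^2V(t)+CtD(1/t)$ for every $s$. The Laplace transform of this
inequality at $1/(mt)$ is
$$
D\big(1/(mt)\big)\le 2m\,V(t)/t+CD(1/t)/m .
$$
If $m$ is a large multiple of $(\log\log t)^2$, the last term is at most half of
the left side, and the lower bound follows.

Momentum and energy are also carried by the Brownian motions and across collisions.
These fluxes are sums of a martingale of variance $O(t)$ and the time integral of
a function $J'$ with $|\la J',h\ra|^2\le C\la h,-\cS h\ra$. By \eqref{KV} their
variance is $O(t)$, so including them does not change the theorem.

\section{Chaos expansion and tree hierarchy}

From now on $\lambda$ is small and
$$
\ell=|\log\lambda|,\qquad \delta=\ell^{-10},\qquad D=D(\lambda).
$$
Constants do not depend on $\lambda$ or $N$. Momenta belong to $(2\pi/N)\Z^2$. We
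take $N$ so large, given $\lambda$, that the sums $N^{-2}\sum_r$ below differ from
the integrals $(2\pi)^{-2}\int dr$ by as little as we wish. This is uniform in the
other momenta, because for fixed $\lambda$ the regions have boundaries of bounded
length and the integrands are uniformly Lipschitz on them. Inner products are
linear in the second argument.

Let $\cE(g,h)=\la g,(\lambda-\cS)h\ra$. The resolvent equation gives
\begin{equation}\label{weak}
\cE(F,F)=D,\qquad \la J,h\ra=\cE(F,h)+\la F,\A h\ra .
\end{equation}
We use this for $h$ a polynomial in sums $\sum_i e^{ik\cdot x_i}\varphi(\xi_i)$
with $\varphi$ a polynomial. There is no difficulty with domains. For a fixed
number of particles $\cL$ is a Fourier multiplier plus a bounded operator, and in
each such sector the norm of $F$ is at most $\lambda^{-1}$ times that of $J$.

The $L^2$ space of a Poisson process $Z$ is the symmetric Fock space over
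$L^2(dz)$, and $h(Z+\delta_z)-h(Z)$ corresponds to $a(z)h$, where $a(z)$ is the
annihilation operator \cite{LP}. The operators $\A$ and $\sum_i\Delta_{x_i}$
describe independent motions, so they are the second quantizations of
$v\cdot\nabla_x$ and $\Delta_x$. We write $a_k(\varphi)$ and $a_k^*(\varphi)$ for
the operators which annihilate and create $N^{-1}e^{ik\cdot x}\varphi(\xi)$. In
particular $J=a_0^*(j)1$. By the Mecke formula, the collision part of $\cE(h,h)$
is $\|\cC h\|^2$, where $\cC=\cC_1+\cC_2$ and
\begin{equation}\label{C}
\begin{split}
\cC_1h(z,z')&=\big(\tfrac12W(x-x')\big)^{1/2}(1-Q)\,[a(z)+a(z')]h,\\
\cC_2h(z,z')&=\big(\tfrac12W(x-x')\big)^{1/2}(1-Q)\,a(z)a(z')h .
\end{split}
\end{equation}
The norm is that of Fock space valued functions in $L^2(dz\,dz')$.

Let $\Pi$ be the projection in $L^2(\mu)$ onto the collision invariants
$1,v_1,v_2,|v|^2,c$. Let $\cF$ be the finite dimensional space of functions which
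are polynomials of degree at most five in $v$ and are annihilated by $\Pi$. Put
$\hat k=k/|k|$, with $\hat 0=e_1$. An orthonormal basis of the invariants is
$$
\sT_k=v\cdot\hat k^\perp,\qquad \sH_k=\frac{4-|v|^2}{\sqrt8},\qquad \sC_k=c,\qquad
\sS^\pm_k=\frac{|v|^2}4\pm\frac{v\cdot\hat k}{\sqrt2}.
$$
We give the \emph{types} $\sT,\sH,\sC$ the \emph{sign} $\vs=0$, and the sound waves
$\sS^\pm$ the sign $\vs=\pm1$. For each type $\alpha$,
\begin{equation}\label{euler}
(k\cdot v)\,\alpha_k=\sqrt2\,\vs_\alpha|k|\,\alpha_k+|k|\,j_{k,\alpha},
\qquad j_{k,\alpha}\in\cF .
\end{equation}
For $\hat k=e_1$ the functions $j_{k,\alpha}$ are the currents \eqref{currents} and
$$
j_{\sS^\pm}=\frac{v_1(|v|^2-4)}4\pm\frac{v_1^2-v_2^2}{2\sqrt2}.
$$

For each $k$, complete these five functions to a real orthonormal basis of
$L^2(\mu)$ containing a fixed basis of $\cF$. A \emph{mode} $s=(k_s,\varphi_s)$ is
a momentum together with an element of this basis. It is \emph{slow} if
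$\varphi_s=\alpha_{k_s}$ for some type $\alpha$, and \emph{fast} if
$\varphi_s\in\cF$. For a slow mode we write $s=(k_s,\alpha)$,
$\vs_s=\vs_\alpha$ and $j_s=j_{k_s,\alpha}$. A \emph{state} $\eta$ is a finite
multiset of modes, and its degree is its size. The states label an orthonormal
basis of Fock space, and $h_\eta$ denotes a coefficient in this basis. Set
$$
K(\eta)=\lambda+\sum_{s\in\eta}|k_s|^2,\qquad
\|h\|_\pm^2=\sum_\eta K(\eta)^{\pm1}|h_\eta|^2 .
$$
Since $\e>0$, the form $\cE(h,h)$ is comparable to $\|h\|_+^2+\|\cC h\|^2$. In
particular
\begin{equation}\label{apriori}
\|F\|_+^2+\|\cC F\|^2\le CD .
\end{equation}
A state is slow if all its modes are, and its \emph{frequency} is then
$\omega(\eta)=\sqrt2\sum_{s\in\eta}\vs_s|k_s|$.

We now define the tree. A pair of slow modes is \emph{balanced} if the two signs
add up to zero. A \emph{root} is a balanced pair with momenta $r,-r$, where
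$\sqrt\lambda\le|r|\le\delta$. An \emph{offspring} of a slow mode $s=(p,\alpha)$ is
a balanced pair $\{s_1,s_2\}$ with
\begin{equation}\label{offspring}
k_{s_1}+k_{s_2}=p,\qquad \rho\le|k_{s_1}|,|k_{s_2}|\le\delta,\qquad
\rho=\begin{cases}|p|/\delta&\text{if }\vs_s=\vs_{s_1}=\vs_{s_2}=0,\\
|p|^{1/2}&\text{otherwise.}\end{cases}
\end{equation}
In both cases $\rho\ge|p|/\delta$ whenever $\rho\le\delta$. The states of depth
zero are the roots, and a root is its own \emph{top pair}. A state of depth $d+1$
is obtained from a state of depth $d$, called a parent, by replacing one member of
the top pair with one of its offspring. The offspring is the new top pair, and the
remaining modes are \emph{spectators}. Let $K_0(\eta)$ be the sum of $|k_s|^2$ over
the top pair. Tree states have the following properties.

\begin{enumerate}
\item[(T1)] The momenta add up to zero. The two top moduli lie in
$[\sqrt\lambda,\delta]$ and differ by a factor at most $1+\delta$. Every spectator
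has modulus at most $2\delta$ times either of them. The modes are distinct, the
degree is at most $\ell-2$, and $K_0\le K\le2K_0$.
\item[(T2)] $|\omega(\eta)|\le CK(\eta)$.
\item[(T3)] The parents of a state are obtained by replacing its top pair with
$(p,\alpha)$, where $p$ is the total momentum of the pair and $\alpha$ is any type
whose sign is opposite to that of the largest spectator.
\end{enumerate}
Properties (T1) and (T3) hold because the top moduli grow by a factor at least
$1/\delta$ at each step. For (T2), a root has frequency zero. A step leaves the
frequency unchanged in the first case of \eqref{offspring}, and changes it by at
most $2\sqrt2|p|=2\sqrt2\rho^2$ in the second. These changes add up geometrically.

Define a vector $w$, supported on the roots, and an operator $G$, which raises the
depth by one, by
\begin{equation}\label{G}
w_{\{s_1,s_2\}}=\frac1N\la j,\varphi_{s_1}\varphi_{s_2}\ra,\qquad
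G_{\chi,\eta}=\frac{|k_s|}N\la j_s,\varphi_{s_1}\varphi_{s_2}\ra .
\end{equation}
Here $\chi$ is obtained from $\eta$ by replacing $s$ with its offspring
$\{s_1,s_2\}$, and the brackets are in $L^2(\mu)$. The tree hierarchy is the
equation $(K_0+iG+iG^*)u=w$, or by depth,
\begin{equation}\label{hier}
K_0u_0+iG^*u_1=w,\qquad K_0u_d+iGu_{d-1}+iG^*u_{d+1}=0,\quad d\ge1 .
\end{equation}
As in \cite{LQSY}, eliminating the deepest level first turns it into a continued
fraction.

\section{Bounds from the tree hierarchy}

The next lemma says that $F$ almost solves an equation of the form \eqref{hier}.
It is proved in Section \ref{removal}.

\begin{lemma}\label{comp}
For every $f$ supported on the tree,
\begin{align}
|D-\la w,F\ra|&\le C(D\log\ell)^{1/2},\label{comp1}\\
|\la w,f\ra-i\la F,(G+G^*)f\ra|&\le C(D\log\ell)^{1/2}\|f\|_+ .\label{comp2}
\end{align}
\end{lemma}

We solve \eqref{hier} with a diffusivity $\sigma_\alpha(y)$ for each type $\alpha$
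and each scale $y=\log(1/|k|)\ge y_0:=\log(1/\delta)$. For an ordered pair of types
$(\beta,\gamma)$ with $\vs_\beta+\vs_\gamma=0$, and $r=(\cos\vartheta,\sin\vartheta)$,
put
$$
b^\alpha_{\beta\gamma}=\frac1{8\pi^2}\int_0^{2\pi}
\la j_{e_1,\alpha},\beta_r\gamma_{-r}\ra^2\,d\vartheta .
$$
Sums over $\beta,\gamma$ run over such pairs. Define
\begin{equation}\label{sigma}
\sigma_\alpha(y)=\sum_{\beta,\gamma}b^\alpha_{\beta\gamma}
\int_{y_0}^{\tau}\frac{dy'}{2+\sigma_\beta(y')+\sigma_\gamma(y')},
\end{equation}
where $\tau=y-y_0$ if $\alpha,\beta,\gamma$ all have sign zero, and $\tau=y/2$
otherwise. The integral is taken to be zero if $\tau\le y_0$. Only values
$y'\le y-y_0$ enter, so \eqref{sigma} defines $\sigma_\alpha$ inductively. These
functions are nonnegative, nondecreasing and Lipschitz with a universal constant.

\begin{lemma}\label{growth}
For $\alpha\in\{\sT,\sH,\sC\}$ the number
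$$
I_\alpha=\sum_{\beta,\gamma}b^\alpha_{\beta\gamma}
\int_{y_0}^{\ell/2}\frac{dy}{2+\sigma_\beta(y)+\sigma_\gamma(y)}
$$
satisfies $C^{-1}\ell^{1/2}\le I_\alpha\le C\ell^{1/2}$.
\end{lemma}

\begin{proof}
Gaussian integration gives
$$
\la j_\sT,\sT_r\sT_{-r}\ra=\sin2\vartheta,\qquad
\la j_{\sS^+},\sS^+_{e_1}\sS^-_{-e_1}\ra=\frac3{2\sqrt2},
$$
and $\la j_\alpha,\sT_r\alpha_{-r}\ra=-\sin\vartheta\int v_1^2\alpha^2d\mu$ for
$\alpha=\sH,\sC$. Thus $b^\sT_{\sT\sT}$, $b^{\sS^+}_{\sS^+\sS^-}$, $b^\sH_{\sT\sH}$
and $b^\sC_{\sT\sC}$ are positive. For $y\ge4y_0$, monotonicity and \eqref{sigma}
give
$$
\sigma_\sT(y)\ge\frac{C^{-1}y}{2+2\sigma_\sT(y)},\qquad
\sigma_{\sS^+}(y)\ge\frac{C^{-1}y}{2+\sigma_{\sS^+}(y)+\sigma_{\sS^-}(y)} .
$$
So $2+\sigma_\sT$ and $2+\sigma_{\sS^+}+\sigma_{\sS^-}$ are at least
$C^{-1}y^{1/2}$.

If $\beta,\gamma\in\{\sH,\sC\}$ then $b^\alpha_{\beta\gamma}=0$ for every $\alpha$,
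because $\beta\gamma$ is radial in $v$ and $j_\alpha$ has angular average zero.
Every other pair either contains $\sT$ or consists of two opposite sound waves.
Hence all denominators which actually occur are at least $C^{-1}y^{1/2}$ for
$y\ge4y_0$. It follows that $I_\alpha$, and all $\sigma_\beta(y)$ with
$y\le\ell/2$, are at most $C(y_0+\ell^{1/2})\le C\ell^{1/2}$. Inserting this in one
term of $I_\alpha$ with a positive coefficient gives the lower bound.
\end{proof}

\begin{lemma}\label{solution}
There is $u$, supported on the tree, such that
$C^{-1}\ell^{1/2}\le\la w,u\ra\le C\ell^{1/2}$ and
$$
\|u\|_+^2\le C\la w,u\ra,\qquad
\|(K_0+iG+iG^*)u-w\|_-\le\ell^{-1}\|u\|_+ .
$$
\end{lemma}

\begin{proof}
For a tree state put
$$
\Sigma(\eta)=\sum_{(k,\alpha)\text{ in the top pair}}
|k|^2\sigma_\alpha(\log1/|k|),\qquad \Lambda=K_0+\Sigma ,
$$
and define $u_0=\Lambda^{-1}w$ and $u_{d+1}=-i\Lambda^{-1}Gu_d$. Then
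\begin{equation}\label{err}
(K_0+iG+iG^*)u-w=(G^*\Lambda^{-1}G-\Sigma)u .
\end{equation}
By (T3), $G^*\Lambda^{-1}G$ is a sum of two operators, one for each member
$(p,\alpha)$ of the top pair. Each changes only the type $\alpha$, to a type
$\alpha'$ of the same sign, and has matrix elements
$$
\frac{|p|^2}{2N^2}\sum_r\sum_{\beta,\gamma}
\frac{\la j_{p,\alpha},\beta_r\gamma_{p-r}\ra\la j_{p,\alpha'},\beta_r\gamma_{p-r}\ra}
{|r|^2(1+\sigma_\beta(\log1/|r|))+|p-r|^2(1+\sigma_\gamma(\log1/|p-r|))}.
$$
The sum is restricted by \eqref{offspring}, so $|p|\le\delta|r|$. Replacing $p-r$
by $-r$ changes the summand by $O(\delta|r|^{-2})$, and changes the region by
annuli of relative width $O(\delta)$. We make this replacement and pass to the
integral, with a total error $O(\delta\ell|p|^2)$. By rotation invariance the
result for $\alpha'=\alpha$ is $|p|^2\sigma_\alpha(\log1/|p|)$.

For $\alpha'\ne\alpha$ the result is zero. If one of the two types is $\sC$, the
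numerator vanishes by parity in $c$. If they are $\sT$ and $\sH$, the numerator is
odd under $r\to-r$. Indeed this acts on $\beta_r\gamma_{-r}$ as $v\to-v$, while
$j_\sT$ is even in $v$ and $j_\sH$ is odd.

Thus the $\|\cdot\|_-$ norm of \eqref{err} is at most $C\delta\ell\|u\|_+$. Pairing
\eqref{err} with $u$ and taking real parts gives $\|u\|_+^2\le C\la w,u\ra$.
Finally, if $j=j_\alpha$, then $\la w,u\ra=\la w,\Lambda^{-1}w\ra$ is a Riemann sum
for $I_\alpha$, and Lemma \ref{growth} applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{res}]
Let $I=\la w,u\ra$. By Lemma \ref{solution} and \eqref{apriori},
$$
\la F,w\ra=i\la F,(G+G^*)u\ra+O\big((DI)^{1/2}\big).
$$
Apply \eqref{comp1} to the left side and \eqref{comp2}, with $f=u$, to the right.
Since $I\ge1$ we obtain
$$
|D-I|\le C(DI\log\ell)^{1/2}.
$$
Therefore $I/(C\log\ell)\le D\le CI\log\ell$, and $I$ is of order $\ell^{1/2}$.
\end{proof}

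\section{Removal of the remaining states}\label{removal}

This section contains the proof of Lemma \ref{comp}. We first show that $F$ is
small on states which contain a fast mode or oscillate rapidly. These estimates
lose powers of $\ell$, which will be absorbed by $\delta$.

The first lemma plays the role of Lemma 4.2 of \cite{LQSY}. Let
$\cC_1^{\rm sl}$ be the part of $\cC_1$ which annihilates a slow mode.

\begin{lemma}\label{contact}
We have $\|\cC_1^{\rm sl}h\|\le C\|h\|_+$. If $h$ has degree at most $\ell+1$, then
$\|\cC_2h\|^2\le C\ell^3\|h\|_+^2$. If moreover all its momenta are at most
$\delta$, then $\|\cC_2h\|^2\le C\ell^2\delta^2\|h\|^2$.
\end{lemma}

\begin{proof}
For an invariant $\alpha$,
$$
(1-Q)\big(e^{ik\cdot x}\alpha(\xi)+e^{ik\cdot x'}\alpha(\xi')\big)
=(e^{ik\cdot x}-e^{ik\cdot x'})(1-Q)\alpha(\xi).
$$
This is $O(|k|)$ on the support of $W$, and different $k$ are orthogonal by
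translation invariance. The first bound follows.

On kernels of a given degree, $\cC_2^*\cC_2$ is at most multiplication by
$\sum_{i<j}W(x_i-x_j)$, a sum of at most $C\ell^2$ terms. For a function $g$ of one
position and any $x'$,
$$
\int W(x-x')|g(x)|^2dx\le C\ell\int(\lambda|g|^2+|\nabla g|^2)\,dx .
$$
To see this, bound the part of $g$ with $|k|\le1$ in the supremum norm, using
$N^{-2}\sum_{|k|\le1}(\lambda+|k|^2)^{-1}\le C\ell$, and the rest in $L^2$. If $g$
has only momenta $|k|\le\delta$, then $\sup|g|^2\le C\delta^2\int|g|^2$.
\end{proof}

The linearized collision operator is
$$
L\psi(\xi)=\int(1-Q)\big(\psi(\xi)+\psi(\xi')\big)\,\mu(d\xi').
$$
It is symmetric and nonnegative, and does not increase the degree of a polynomial.
If a polynomial $\psi$ lies in its kernel, then $\psi(\xi)+\psi(\xi')$ is unchanged
by collisions. Taking $c=c'$ and using the classical description of collision
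invariants, we find that $\psi(\cdot,c)$ is a combination of $1,v_1,v_2,|v|^2$.
Taking $c\neq c'$ shows that only the constant may depend on $c$. Hence $L$ is
invertible on $\cF$. For $\varphi\in\cF$ put
$$
\psi=L^{-1}\varphi,\qquad \theta(\xi,\xi')=(1-Q)\big(\psi(\xi)+\psi(\xi')\big).
$$
If $\beta$ and $\gamma$ are invariants, then
$(\beta(\xi)+\beta(\xi'))(\gamma(\xi)+\gamma(\xi'))$ is fixed by $Q$. Since $\theta$
is symmetric and $Q\theta=0$, this gives
\begin{equation}\label{theta}
\la\theta,\beta\otimes\gamma\ra=-\la\varphi,\beta\gamma\ra .
\end{equation}
For a Fock space valued function $Y(z,z')$ define
$$
B_kY=\frac1N\iint\big(2W(x-x')\big)^{1/2}e^{-ik\cdot x}\theta(\xi,\xi')Y(z,z')\,dz\,dz' .
$$
By the Parseval and Schwarz inequalities,
$\sum_k\|B_kY\|^2\le C\|\varphi\|^2\|Y\|^2$. Let $\hat W$ be the Fourier transform
of $W$. From \eqref{C},
\begin{equation}\label{BG}
B_k\cC_1=\big(\hat W(0)+\hat W(k)\big)a_k(\varphi),\qquad
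B_k\cC_2=\frac1N\sum_r\hat W(r)\,(a_{k-r}\otimes a_r)(\theta),
\end{equation}
where $(a_p\otimes a_r)(\beta\otimes\gamma)=a_p(\beta)a_r(\gamma)$, extended
linearly. Note that $\hat W(0)+\hat W(k)$ is bounded away from zero, since it is
positive and continuous and $\hat W$ vanishes at infinity.

Call a slow state \emph{oscillating} if $|\omega|\ge\delta^{-1/2}K$.

\begin{lemma}\label{small}
With sums restricted to states of degree at most $\ell$,
\begin{align}
\sum_{\chi\text{ containing a fast mode}}|F_\chi|^2&\le C\ell^3D,\label{fast}\\
\sum_{\chi\text{ oscillating}}K(\chi)|F_\chi|^2&\le C\delta\ell^3D .\label{osc}
\end{align}
\end{lemma}

\begin{proof}
Let $F_m$ be the part of $F$ of degree $m$. Then $\cC_1F_m+\cC_2F_{m+1}$ is the
part of $\cC F$ of degree $m-1$. By \eqref{apriori} and Lemma \ref{contact},
$\sum_{m\le\ell}\|\cC_1F_m\|^2\le C\ell^3D$. The first identity in \eqref{BG} now
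gives
$$
\sum_{m\le\ell}\sum_k\|a_k(\varphi)F_m\|^2\le C\ell^3\|\varphi\|^2D .
$$
Summing over the basis of $\cF$ proves \eqref{fast}.

Let $g$ be a finite combination of slow states of degree at most $\ell$. Then
$\la J,g\ra=0$, and $\cE(g,g)\le C\ell^3\|g\|_+^2$ by Lemma \ref{contact}. By
\eqref{euler}, $\A g=i\omega g+h$, where every state in $h$ contains exactly one
fast mode and $\|h\|\le C\|g\|_+$. So \eqref{weak} and \eqref{fast} give
$$
|\la F,\omega g\ra|\le C(\ell^3D)^{1/2}\|g\|_+ .
$$
By duality, $\sum\omega^2K^{-1}|F_\chi|^2\le C\ell^3D$, the sum being over slow
states of degree at most $\ell$. This implies \eqref{osc}.
\end{proof}

The next lemma replaces a fast mode by the offspring of a slow one. It is a second
order Boltzmann--Gibbs principle in the sense of \cite{GJ}, and it is the source of
the factor $\log\ell$. Let $\eta$ be a tree state, $s=(p,\alpha)$ a member of its
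top pair, and $\zeta=\eta\setminus s$. Put
$$
X(\eta,s)=\la\zeta,a_p(j_s)F\ra-\frac1N\sum_{\{s_1,s_2\}\text{ offspring of }s}
\la j_s,\varphi_{s_1}\varphi_{s_2}\ra F_{\zeta\cup\{s_1,s_2\}} .
$$
The number $X_0=D-\la w,F\ra$ has the same form, with $\zeta$ empty, $p=0$, $j$ in
place of $j_s$, and the roots in place of the offspring.

\begin{lemma}\label{split}
$|X_0|^2+\sum_{\eta,s}|X(\eta,s)|^2\le CD\log\ell$.
\end{lemma}

\begin{proof}
The state $\zeta$ determines $p$, and it leaves at most three choices for $\alpha$.
So we fix one choice for each $\zeta$ and sum over $\zeta$, including the empty
state. Apply \eqref{BG} with $\varphi=j_s$:
$$
\la\zeta,a_p(j_s)F\ra=\frac{\la\zeta,B_p\cC F\ra}{\hat W(0)+\hat W(p)}
-\frac1N\sum_r\frac{\hat W(r)}{\hat W(0)+\hat W(p)}
\la\zeta,(a_{p-r}\otimes a_r)(\theta)F\ra .
$$
Expanding $j_s$ in the basis of $\cF$ and using \eqref{apriori}, we see that the
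squares of the first terms add up to at most $CD$.

The second term has the form $N^{-1}\sum_\chi c(\zeta,\chi)F_\chi$. Here $\chi$ is
$\zeta$ together with two new modes, each slow or fast, of momenta $r$ and $p-r$.
There are boundedly many $\chi$ for each $r$. Their coefficients are
$O(|\hat W(r)|)$, because the modes of $\zeta$ are distinct and so no occupation
number exceeds three. Also $K(\chi)$ is comparable to $\lambda+|p|^2+|r|^2$. For
any part of this sum, Schwarz's inequality gives
\begin{equation}\label{CS}
\sum_\zeta\Big|\frac1N\sum_\chi c(\zeta,\chi)F_\chi\Big|^2
\le mA\sum_\chi K(\chi)|F_\chi|^2,\qquad
A=\sup_\zeta\frac1{N^2}\sum_\chi\frac{|c(\zeta,\chi)|^2}{K(\chi)} .
\end{equation}
The sum on the right is over the states $\chi$ which occur, and $m$ bounds the
number of $\zeta$ giving the same $\chi$. We always have $m\le\ell^2$ and
$A\le C\ell$.

By \eqref{theta}, the coefficient of an offspring is
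$(1+O(\delta))\la j_s,\varphi_{s_1}\varphi_{s_2}\ra$, since it occurs for two values
of $r$. These terms cancel the sum in the definition of $X$, up to an error which
contributes $C\delta^2\ell^3D$ by \eqref{CS}. It remains to bound the pairs which
are not offspring.

Pairs in which one new momentum is at most $2\delta|p|$, with $p\neq0$, have
$A\le C\delta^2$ and contribute $C\delta^2\ell^2D$. For all other pairs with
$p\ne0$, (T1) shows that the two new modes are among the three largest of $\chi$.
So we may now take $m=3$. Pairs in which one momentum exceeds $\delta$ have
$$
A\le\frac C{N^2}\sum_r\frac{|\hat W(r)|^2}{\max(\delta^2,|r|^2)}\le C\log\ell .
$$
Assume from now on that both new momenta are at most $\delta$. Pairs containing a
fast mode contribute $C\delta^2\ell^3D$, by \eqref{fast} and Schwarz's inequality
without the weight $K$. Oscillating states $\chi$ contribute $C\delta\ell^4D$, by
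\eqref{osc} and \eqref{CS}.

We claim that the remaining pairs have $A\le C\log\ell$, which will finish the
proof. Let $r_0=2|p|/\delta$ if $p\ne0$, and $r_0=\sqrt\lambda$ if $p=0$. The region
$|r|<r_0$ contributes at most $C\log\ell$ to $A$. Suppose $|r|\ge r_0$, so that
$K(\chi)\le C|r|^2$. By (T2), $|\omega(\zeta)|\le C|p|$. If the new pair is not
balanced, then $|\omega(\chi)|\ge|r|\ge|r|^2/\delta$, and $\chi$ is oscillating.

Suppose the pair is balanced. Since it is not an offspring, $p\neq0$ and we are in
the second case of \eqref{offspring}, with $|r|\le2|p|^{1/2}$. The range
$\delta|p|^{1/2}\le|r|\le2|p|^{1/2}$ contributes $C\log\ell$. In the range
$r_0\le|r|<\delta|p|^{1/2}$, let $\vs'$ be the sign of the mode of momentum $r$,
and let $\vartheta$ be the angle between $r$ and $p$. By (T2),
\begin{align*}
\omega(\chi)&=\omega(\eta)+\sqrt2\big(\vs'(|r|-|p-r|)-\vs_s|p|\big)\\
&=\sqrt2\,|p|\big(\vs'\cos\vartheta-\vs_s+O(|p|/|r|)\big).
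\end{align*}
If $\chi$ is not oscillating, then
$$
|\vs'\cos\vartheta-\vs_s|\le C\kappa(|r|),\qquad
\kappa(q)=\frac{|p|}q+\frac{q^2}{\delta^{1/2}|p|}.
$$
As $\vs'$ and $\vs_s$ are not both zero, such angles have measure at most
$C\kappa(|r|)^{1/2}$. The contribution to $A$ is therefore at most
$C\int\kappa(q)^{1/2}dq/q$ over $r_0\le q\le\delta|p|^{1/2}$. This is bounded.
\end{proof}

We cannot use a function on the tree directly as a test function in \eqref{weak},
because of the factor $\ell^3$ in Lemma \ref{contact}. A product of two conserved
fields contains a term in which both factors see the same particle, and this term
must be put back. If $\eta$ has top pair $\{s_1,s_2\}$ and set of spectators
$\zeta$, define
$$
\cM\eta=\frac1N\,a_p^*\big((1-\Pi)(\varphi_{s_1}\varphi_{s_2})\big)\zeta,\qquad
p=k_{s_1}+k_{s_2},
$$
and extend linearly. The spectators determine $p$. Summing over the top pair by
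Schwarz's inequality gives, for $f$ on the tree,
\begin{equation}\label{merge}
\|\cM f\|^2\le C\sum_\zeta\Big(\frac1N\sum_{\eta\text{ with spectators }\zeta}
|f_\eta|\Big)^2\le C\ell\|f\|_+^2 .
\end{equation}

\begin{lemma}\label{embed}
If $f$ is supported on the tree and $h=f+\cM f$, then $\cE(h,h)\le C\|f\|_+^2$.
\end{lemma}

\begin{proof}
All momenta in $\cM f$ are at most $\delta$. By \eqref{merge} and Lemma
\ref{contact}, the squared norms $\|\cM f\|_+^2$, $\|\cC_1^{\rm sl}\cM f\|^2$ and
$\|\cC_2\cM f\|^2$ are at most $C\delta^2\ell^3\|f\|_+^2$. Also
$\|\cC_1f\|\le C\|f\|_+$. We are left with $\cC_2f$ and the part of $\cC_1\cM f$
which annihilates the fast mode.

Consider first the terms of $\cC_2f$ in which a spectator is annihilated. The
resulting state $\zeta$ still contains a top mode. Let $q$ be its largest modulus.
The annihilated spectator has modulus at most $2\delta q$, and its momentum
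determines that of the other annihilated mode. So at most $C(\delta qN)^2$ states
$\eta$ lead to $\zeta$, and each contributes a function of $(z,z')$ of norm at most
$C|f_\eta|/N$. Each $\eta$ leads to at most $\ell^2$ states $\zeta$, and
$q^2\le K(\eta)$. The squared norm of these terms is therefore at most
$C\delta^2\ell^2\|f\|_+^2$.

In the remaining terms the resulting state is the set of spectators. Let the top
pair of $\eta$ have momenta $r,r'$ and profiles $\beta,\gamma$, and put
$\varphi=(1-\Pi)(\beta\gamma)$. Then $\eta$ contributes
$N^{-2}f_\eta(W/2)^{1/2}$ times
\begin{align*}
(1-Q)\big[&e^{i(r\cdot x+r'\cdot x')}\beta(\xi)\gamma(\xi')
+e^{i(r'\cdot x+r\cdot x')}\gamma(\xi)\beta(\xi')\\
&+e^{ip\cdot x}\varphi(\xi)+e^{ip\cdot x'}\varphi(\xi')\big].
\end{align*}
At $x=x'$ this vanishes, because the bracket is then a multiple of
$$
(\beta(\xi)+\beta(\xi'))(\gamma(\xi)+\gamma(\xi'))
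-\Pi(\beta\gamma)(\xi)-\Pi(\beta\gamma)(\xi'),
$$
which is fixed by $Q$. Hence it is $O(|r|)$ in $L^2(\mu\otimes\mu)$ on the support
of $W$. There are at most $C(\delta N)^2$ top pairs for given spectators, so the
squared norm of these terms is at most $C\delta^2\|f\|_+^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comp}]
The bound \eqref{comp1} is contained in Lemma \ref{split}. For \eqref{comp2}, use
\eqref{weak} with $h=f+\cM f$. We have $\la J,h\ra=\la w,f\ra$, and
$|\cE(F,h)|\le CD^{1/2}\|f\|_+$ by Lemma \ref{embed}. It remains to compute
$\la F,\A f\ra$ and $\la F,\A\cM f\ra$.

By \eqref{euler},
$$
\A f=i\omega f+i\sum_\eta f_\eta\sum_{s\in\eta}|k_s|\,a^*_{k_s}(j_s)(\eta\setminus s).
$$
By (T2), $|\la F,\omega f\ra|\le CD^{1/2}\|f\|_+$. The terms in which $s$ is a
spectator have total norm at most $C\delta\|f\|_+$, and they contain a fast mode.
By \eqref{fast} they contribute at most $C\delta(\ell^3D)^{1/2}\|f\|_+$. The terms
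in which $s$ belongs to the top pair contribute
$$
i\la F,Gf\ra+i\sum_{\eta,s}f_\eta|k_s|\,\overline{X(\eta,s)} ,
$$
and the last sum is at most $C(D\log\ell)^{1/2}\|f\|_+$ by Lemma \ref{split}.

Next, $\|\A\cM f\|\le C\ell\delta\|\cM f\|$. Every state in $\A\cM f$ is slow or
contains a fast mode. By \eqref{fast} and \eqref{merge}, the latter states
contribute at most $C\delta\ell^3D^{1/2}\|f\|_+$. By \eqref{euler}, the slow part is
$$
i\sum_\eta f_\eta\sum_\alpha\frac{|p|}N
\la j_{p,\alpha},\varphi_{s_1}\varphi_{s_2}\ra\;\zeta\cup\{(p,\alpha)\},
$$
with $\zeta$, $s_1$, $s_2$ and $p$ as in the definition of $\cM$. The roots
contribute nothing, since $p=0$ for them. The terms in which $\alpha$ has the sign
prescribed by (T3) add up to $iG^*f$.

In each of the other terms, the state is obtained from a tree state by changing the
sign of a top mode of momentum $p$. By (T1) and (T2) it has $|\omega|\ge|p|$, while
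$K$ is comparable to $|p|^2\le\delta|p|$. So it is oscillating. Each such state
arises from at most two sets $\zeta$. By \eqref{merge}, the sum of these terms has
$\|\cdot\|_-$ norm at most $C\ell^{1/2}\|f\|_+$. By \eqref{osc} it contributes at
most $C\ell^2(\delta D)^{1/2}\|f\|_+$.

Since $\delta=\ell^{-10}$, we have shown that
$$
\la F,\A h\ra=i\la F,(G+G^*)f\ra+O\big((D\log\ell)^{1/2}\|f\|_+\big),
$$
and \eqref{comp2} follows.
\end{proof}

\end{document}
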